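\documentclass{amsart}
\usepackage{amssymb,amsmath}

\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\spec}{\sf Spec}
\DeclareMathOperator{\Proj}{\sf Proj}
\DeclareMathOperator{\serre}{Serre}
\DeclareMathOperator{\modd}{mod}
\DeclareMathOperator{\qgr}{qgr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\cc}{\mathcal}
\newcommand{\bb}{\mathbb}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
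\newtheorem*{theo}{Theorem}
\newtheorem*{sublem}{Sublemma}
\theoremstyle{definition}
\newtheorem*{defs}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Reconstructing local rings from lattices of Serre subcategories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a normal local domain of dimension at least three which is
essentially of finite type over an uncountable field of characteristic
zero, or is the ring of a complex analytic germ. It is shown that the
abstract lattice of Serre subcategories of $\modd R$, equivalently the
topological space $\spec R$, determines the ring $R$. For an arbitrary
normal excellent local $\bb Q$-algebra of dimension at least three the
lattice determines all closed subschemes of codimension at least two. Over
countable fields it need not determine even the function field: retract
rational tori of the same dimension have homeomorphic local spectra.
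\end{abstract}

\maketitle

\section{Introduction}

Gabriel~\cite{Ga} showed that the Serre subcategories of coherent sheaves on
a noetherian scheme correspond to its specialization closed subsets, and
that the scheme can be recovered from its category of sheaves.
Thomason~\cite{Th} and Balmer~\cite{Ba} obtained the analogues for perfect
complexes, and Buan, Krause and Solberg~\cite{BKS} recast both theories in
terms of lattices. Garkusha and Prest~\cite{GP} treated $\Proj A$ for a
coherent graded ring $A$, using the lattice of tensor Serre subcategories of
$\qgr A$.

In all these theorems the lattice supplies only the topological space. The
local rings are put in afterwards, as endomorphism rings in quotient
categories. One would like to know whether this second step is needed.

For a noetherian ring $R$ let $L_{\serre}(\modd R)$ be the lattice of Serre
subcategories of finitely generated modules. Its completely join-irreducible
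elements are the subcategories supported on the sets $V(\fp)$. An
isomorphism between two such lattices is therefore the same thing as a
homeomorphism of spectra, and the question is whether the Zariski topology
determines the structure sheaf.

Koll\'ar, Lieblich, Olsson and Sawin~\cite{KLOS} proved that it does for
normal, geometrically integral projective varieties in characteristic zero,
provided that the dimension is at least four. Dimension three suffices over
finitely generated fields and dimension two over uncountable ones. Castle
and O'Gorman~\cite{CO} have since treated quasi-projective varieties over
uncountable algebraically closed fields of any characteristic. These results
take the whole variety as input. A local scheme has just one closed point,
and no two of its non-empty closed subsets are disjoint. Our main result
says that it is rigid nevertheless.

\begin{theo}[Reconstruction]
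Let $R$ and $S$ be normal local domains of dimension at least three. Suppose
that each of them is either essentially of finite type over an uncountable
field of characteristic zero, or the local ring of a complex analytic space.
Then every lattice isomorphism
$L_{\serre}(\modd R)\cong L_{\serre}(\modd S)$ is induced by a unique ring
isomorphism $R\cong S$.
\end{theo}

Thus the inclusions among the subvarieties through a single point of a
normal complex threefold determine the local ring at that point, and with it
the function field. The theorem fails in dimension two, where the spectrum
of a local domain remembers only its cardinality. The universal
homeomorphisms given by $\bb C[t^2,t^3,y,z]\subset\bb C[t,y,z]$ and, in
characteristic $p$, by $k[x^p,xy,y^p,z]\subset k[x,y,z]$ show that neither
normality nor characteristic zero can simply be dropped.

For more general rings everything in codimension two is still determined.

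\begin{theo}[Codimension two]
Let $R$ and $S$ be normal excellent local domains of dimension at least
three containing $\bb Q$. Every homeomorphism $\spec R\to\spec S$ extends to
an isomorphism $\fa\mapsto\fa'$ between the lattices of all ideals which
preserves products, and there are compatible ring isomorphisms
$R/\fa\cong S/\fa'$ for all $\fa$ of height at least two.
\end{theo}

One cannot go on to conclude that $R\cong S$, even for smooth varieties.

\begin{theo}[Countable fields]
Let $T$ and $T'$ be retract rational tori of the same dimension over a
countable field of characteristic zero. Then $\spec\cc O_{T,1}$ and
$\spec\cc O_{T',1}$ are homeomorphic. In particular, some smooth fourfold
over $\bb Q$ which is not stably rational has a local ring with the same
lattice of Serre subcategories as
$\bb Q[x_1,\ldots,x_4]_{(x_1,\ldots,x_4)}$.
\end{theo}

The proofs begin in dimension three, where we show that a homeomorphism
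preserves intersection multiplicities. Testing whether the traces of
hypersurfaces on two subvarieties can be glued is the idea of linkage
from~\cite{KLOS}. Here it is applied to an infinite family of hypersurfaces,
so that their traces need not be irreducible. From multiplicities we pass to
units and to completions. Cross-ratios, used as in von Staudt's
coordinatization, show that the resulting formal isomorphism is algebraic in
codimension two. A Hartogs type theorem in the spirit of Zorn~\cite{Zo} and
Palais~\cite{Pa} then gives the Reconstruction Theorem. The last theorem
combines Saltman's lifting property~\cite{Sa} with a back-and-forth
construction, a method that R.~Wiegand~\cite{Wi} used for surfaces over
finite fields.

All rings in this paper are commutative. A local ring will be called
{\it good\/} if it is a normal excellent domain of dimension at least three
containing $\bb Q$.

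\section{Preliminaries}

Until the end of Section~\ref{s:rec} we fix good rings $(R,\fm)$, $(S,\fn)$
and a homeomorphism $\phi:\spec R\to\spec S$. The image of a prime $\fp$, or
of a closed set $Z$, is written $\fp'$, or $Z'$. The induced isomorphism
between the groups of Weil divisors is written $\phi_*$. Everything proved
for $\phi$ applies to $\phi^{-1}$ as well.

The completion $\wh R$ is good, and radical ideals of $R$ remain radical in
it. The symbolic powers of any prime of $R$ tend to zero $\fm$-adically, by
Chevalley's theorem. An element $x\in\fm$ is {\it squarefree\/} if $xR$ is a
non-zero radical ideal. Two elements of $\fm$ are {\it coprime\/} if they
generate an ideal of height two; they then form a regular sequence. An
element {\it avoids\/} a set of primes if it lies in none of them. By prime
avoidance, an ideal contained in no member of a finite set of primes is
generated by elements avoiding that set.

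\begin{lem}\label{sqfree}
If $x,y$ are coprime, then $x+\lambda y^n$ is squarefree for all but
finitely many pairs $\lambda\in\bb Q^\times$, $n\geq1$. For any finite set
$F$ of non-maximal primes, the squarefree elements avoiding $F$ are dense in
$\fm\wh R$.
\end{lem}

\begin{proof}
The ring $\wh R$ is finite over a power series ring $P=\kappa[[x,y,\ldots]]$,
and is \'etale over it after inverting some non-zero $\delta\in P$. The
elements $x+\lambda y^n$ are pairwise non-associated primes of $P$. One that
does not divide $\delta$ generates a generically reduced ideal of $\wh R$,
which is radical by normality. For the second claim, given $0\ne x\in\fm$,
choose $y$ coprime to $x$ and avoiding $F$. Each member of $F$ contains
$x+y^n$ for at most one $n$.
\end{proof}

\begin{lem}\label{additive}
Suppose that $R$ is complete.
\begin{enumerate}
\item A continuous additive map $e:\fm\to\fm$ with $e(x)\in xR$ for a dense
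set of $x$ is multiplication by an element of $R$.
\item A local endomorphism $\sigma$ of $R$ with $\sigma(x)R=xR$ for a dense
set of $x\in\fm$ is the identity.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Ideals are closed, so $e(x)\in xR$ for all $x$. Write $e(x)=c_xx$ for
$x\ne0$. If $x,y$ are coprime, then $(c_{x+y}-c_x)x=(c_y-c_{x+y})y$, whence
$c_x-c_y\in(x,y)$. Any two non-zero elements of $\fm^N$ are coprime to a
third one. Hence $c_y$ has a limit $c$ as $y\to0$, and $c_x-c\in xR$.
Subtracting $c$ from $e$, we may assume that $e(x)\in x^rR$ for all $x$,
where $r=2$.

Suppose that this holds for some $r\geq2$, and let $e(x)=\alpha x^r$. For $y$
coprime to $x$, additivity gives a relation
$\alpha x^r+\beta y^r-\gamma(x+y)^r=0$. All coefficients of a homogeneous
relation between $x$ and $y$ lie in $(x,y)$. So $r\gamma$ and
$\alpha-\gamma$ do, and hence so does $\alpha$. Letting $y\to0$ we get
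$\alpha\in xR$. By induction on $r$, $e=0$.

(2) On $\fm$ the map $\sigma$ is multiplication by some $c\ne0$. Applying it
to $x^2$ gives $c=1$, and applying it to $ax$ gives $\sigma(a)=a$.
\end{proof}

\begin{defs}
A ring isomorphism $\theta:\wh R\to\wh S$ {\it realizes\/} $\phi$ if
$\theta(\fp\wh R)=\fp'\wh S$ for every prime $\fp$ of $R$.
\end{defs}

There is at most one such $\theta$, by Lemmas~\ref{sqfree}
and~\ref{additive}(2). If it exists and $0\ne x\in R$, then the divisor of
$\theta(x)$ is the pull-back of $\phi_*\dv x$. By faithful flatness the
latter is principal. So there is $x'\in S$ with
\begin{equation}\label{prime}
 \dv x'=\phi_*\dv x,\qquad\theta(x)\wh S=x'\wh S.
\end{equation}

\begin{lem}\label{curves}
Let $\theta:\wh R\to\wh S$ be an isomorphism such that
$\theta(\fc\wh R)=\fc'\wh S$ for all but finitely many primes $\fc$ with
$\dim R/\fc=1$. Then $\theta$ realizes $\phi$.
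\end{lem}

\begin{proof}
Let $n=\dim R/\fp\geq2$. We claim that $\fp\wh R$ is the intersection of the
$\fc\wh R$ over the non-exceptional $\fc\supset\fp$. If $g\notin\fp\wh R$,
then $g$ lies outside a minimal prime $\mathfrak P$ of $\fp\wh R$. Take
$b\in\fm\setminus\fp$ lying in all exceptional primes. Choose $n-1$ elements
of $\fm$ which are part of a system of parameters of $R/\fp$ and which,
together with $bg$, form a system of parameters of $\wh R/\mathfrak P$. A
prime minimal over $\mathfrak P$ and these elements does not contain $bg$.
It contracts to a non-exceptional $\fc$, and $g\notin\fc\wh R$.

The claim and its analogue for $S$ give $\theta(\fp\wh R)=\fp'\wh S$. Each
remaining prime is a sum of primes of height one.
\end{proof}

Finally, let $x,y$ be a regular sequence in the maximal ideal of a
noetherian local ring $C$, and suppose that
$(x,y)=(x,u)=(y,u)=(x,v)=(y,v)$. Write $u=\alpha x+\beta y$ and
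$v=\gamma x+\delta y$. The coefficients are units, and are unique modulo
$(x,y)$. The {\it cross-ratio\/}
 $$[x,y,u,v]=\alpha\delta/\beta\gamma\in C/(x,y)$$
depends only on the four principal ideals. It is compatible with flat local
extensions, and the conditions for its existence descend along them. For a
unit $a$ we have $[x,y,x+y,x+ay]=a$.

\section{Restricting divisors to surfaces}

In this section and the next two we assume that $\dim R=3$. Let $U$ be the
punctured spectrum. A {\it curve\/} is a prime of height two. A
{\it surface\/} is a reduced closed subscheme of pure codimension one,
possibly empty. Restrictions of line bundles and Cartier divisors to a
surface $Z$ always mean restrictions to $Z\cap U$.

The scheme $U$ is Cohen--Macaulay. So $H^1(U,\cc L)$ has finite length for
every line bundle $\cc L$ on $U$, by Grothendieck's finiteness
theorem~\cite[Exp.~VIII]{SGA}.

Let $\bar R$ be obtained from $\wh R$ by extending a coefficient field to
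its algebraic closure and completing. This is a good ring, and $\Pic U$
embeds in the Picard group of its punctured spectrum $\bar U$. For
$0\ne z\in\fm$ the scheme $V(z)\cap\bar U$ is
connected~\cite[XIII.2.1]{SGA}. Its ring of functions is therefore local,
and it is finite over $\bar R$ and of depth two. We use the following
results of Boutot~\cite{Bo}; see also \cite[\S\S1--2]{Ko}. The group
$\Pic\bar U$ is the group of rational points of a group scheme locally of
finite type over the residue field. Its group of components is finitely
generated. The bundles that are trivial on $V(z)$ form a closed subgroup,
because in depth at least two the unit section of the local Picard functor
is a closed immersion.

\begin{lem}\label{lef}
For any finite set $F$ of non-maximal primes there is a squarefree $z$
avoiding $F$ such that $\Pic U\to\Pic(V(z)\cap U)$ is injective.
\end{lem}

\begin{proof}
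We first deal with one bundle at a time.

\begin{sublem}
Let $\cc L\in\Pic\bar U$.
\begin{enumerate}
\item If $\cc L$ is non-trivial, there is $n$ such that $\cc L$ is
non-trivial on $V(zc)$ for all non-zero $z\in\fm$ and $c\in\fm^n$.
\item If $\cc L$ has infinite order, it has infinite order on $V(z)$ for some
squarefree $z\in R$ avoiding $F$.
\end{enumerate}
\end{sublem}

\begin{proof}
(1) Let $\fm^n$ kill $H^1(\bar U,\cc L^{\pm1})$. Every section of
$\cc L^{\pm1}$ on $V(zc)$ then restricts to a section on $V(z)$ which lifts
to $\bar U$. If $\cc L$ is trivial on $V(zc)$, we obtain sections of $\cc L$
and $\cc L^{-1}$ whose product equals $1$ on $V(z)$. This product is a unit
of $\bar R$, so $\cc L$ is trivial.

(2) Take a squarefree $x$ avoiding $F$, and $y$ coprime to $x$. If $\cc L$
has infinite order on $V(x)$ we are done. Otherwise we replace $\cc L$ by a
power having a trivialization $\sigma$ on $V(x)$. With $n\geq1$ as in (1),
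lift $y^n\sigma$ and $y^n\sigma^{-1}$ to sections $s$ and $s^*$ on $\bar U$.
Then $ss^*=y^{2n}+ax$ with $a\in\bar R$.

For $\lambda\in\bb Q^\times$ put $Z_\lambda=V(x+\lambda y^{2n+1})$. On
$Z_\lambda\cap\bar U$ the sections $\sigma_\lambda=s/y^n$ and $s^*/y^n$ are
regular, and their product is the unit $1-\lambda ay$. So $\sigma_\lambda$
trivializes $\cc L$ on $Z_\lambda$. It has the same value as $\sigma$ at
every point of $V(x,y)\cap\bar U$. Let $z$ be a product of $n+1$ distinct
squarefree elements $x+\lambda y^{2n+1}$ avoiding $F$.

Suppose that $\tau$ trivializes $\cc L^m$ on $V(z)$, where $m\geq1$. On
$Z_\lambda$ write $\tau=u_\lambda\sigma_\lambda^m$. Each $u_\lambda$ is a
unit of a complete local ring with the same residue field as $\bar R$. These
units agree on the reduced scheme $V(x,y)\cap\bar U$, so they have the same
residue. Choose $m$th roots $v_\lambda$ having the same residue. They too
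agree at the points of $V(x,y)\cap\bar U$. The $v_\lambda\sigma_\lambda$ are
sections of the finite \'etale scheme of $m$th roots of $\tau$. They agree
pointwise on the overlaps of the $Z_\lambda$, and so they glue. Thus $\cc L$
is trivial on $V(z)$, contrary to (1).
\end{proof}

For squarefree $z$ avoiding $F$, let $K_z\subset\Pic\bar U$ be the kernel of
restriction to $V(z)$. It decreases when $z$ is multiplied by a further
coprime squarefree factor. By part (1) of the sublemma, such a factor
removes any given non-trivial element. Hence $K_z$ has dimension zero for
suitable $z$, and is then a finitely generated group. Part (2), with the
minimal primes of $z$ added to $F$, lowers its rank until it is finite.
Part (1) then makes it trivial.
\end{proof}

\begin{defs}
Let $\Sigma_0$ be the finite set of curves $w$ such that $R_w$ or $S_{w'}$
is singular. A surface or divisor is {\it admissible\/} if its support
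contains no member of $\Sigma_0$. In $\spec S$ we use the set $\Sigma_0'$.
\end{defs}

Admissible divisors are Cartier on $U$, and $\phi_*$ preserves
admissibility. For a rational function $h$, the notation $h|_Y=1$ means that
$h$ is regular with value $1$ at the generic points of $Y$.

\begin{prop}\label{aux}
Let $Y$ be an admissible surface and $F$ a finite set of non-maximal primes.
There is an admissible surface $L$, containing no member of $F$ and no
component of $Y$, with the following property. If an admissible divisor $D$
has no component in common with $Y\cup L$ and $D|_{Y\cup L}=0$, then
$D=\dv h$ with $h|_Y=1$.
\end{prop}

\begin{proof}
Add $\Sigma_0$ and the generic points of $Y$ to $F$, and take $z$ as in
Lemma~\ref{lef}. Choose a squarefree $c$ which avoids $F$, is coprime to $z$
and kills $H^1(U,\cc O(-Y))$. Put $L=V(zc)$. If $D|_{Y\cup L}=0$, then
$D=\dv h_0$, and $h_0$ restricts to a unit on $(Y\cup L)\cap U$. By the
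choice of $c$, its restriction to $Y\cap U$ lifts to some $u\in R$. We may
assume $Y\ne\emptyset$. Then $u$ is a unit, since it has no zeros on
$Y\cap U$. Take $h=h_0/u$.
\end{proof}

We call $L$ an {\it auxiliary surface\/} for $Y$.

\section{Intersection multiplicities}

Let $Z$ be an irreducible admissible surface, and let $w$ be a curve on it
such that $Z$ is regular at $w$ and $Z'$ is regular at $w'$. For an
admissible divisor $D$ not containing $Z$, denote by $i(D)$ the order of
$D|_Z$ at $w$, and by $i'(D)$ the order of $(\phi_*D)|_{Z'}$ at $w'$. Our aim
is to prove that $i=i'$. The following lemma provides the obstruction that
we shall use.

\begin{lem}\label{disc}
Let $b,f\in\fn\setminus w'$, and let $y\in S$ have order $m\geq1$ at $w'$ on
$Z'$. Let $I$ be an ideal of $S$ all of whose elements have order greater
than $m$ there. For large $N$, no element of $1+IS_b$ has the same zero set
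as $f^N+y$ on $Z'\setminus V(b)$.
\end{lem}

\begin{proof}
Resolve the singularities of $Z'$~\cite{Li} in such a way that the strict
transform of $V(w')$ is regular. Completing at a closed point of that
transform gives a local homomorphism $\iota:S\to V[[t]]$, with
$V=\kappa[[\pi]]$, which kills the ideal of $Z'$ and turns the order at $w'$
into the $t$-adic order. After replacing $t$ by $\pi^ct$ with $c$ large, we
have
 $$\iota(b)=\beta u_0,\qquad\iota(y)=\eta t^mu_1,\qquad\iota(f)=\lambda u_2,$$
where $u_j\in1+\pi V[[t]]$, the elements $\beta,\eta,\lambda\in V$ are
non-zero, and $\lambda\in\pi V$.

Take $N$ with $\mu=\lambda^N/\eta\in\pi V$. By Weierstrass preparation
$\iota(f^N+y)$ has roots in the open unit disc of an algebraic closure of
$V[1/\pi]$. For each such root $\alpha$, the element $-\mu\alpha^{-m}$ is
integral with residue $1$.

Suppose that $u\in1+IS_b$ has the same zero set as $f^N+y$. Then
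$\iota(u)\in V[[t]][1/\pi]$ is congruent to $1$ modulo $t^{m+1}$ and has the
same roots $\alpha$. Therefore
 $$\iota(u)=\epsilon(t)\prod_\alpha(1-t/\alpha)^{e_\alpha},\qquad
   \epsilon\in1+tV[[t]],\quad e_\alpha\geq1.$$
The coefficient of $t^m$ in $\log\iota(u)$ is zero, and
$\log\epsilon\in V[[t]]$ because $V\supset\bb Q$. So
$\sum e_\alpha\alpha^{-m}$ is integral. Multiplying by $-\mu$ and taking
residues gives $\sum e_\alpha=0$ in $\kappa$, which is impossible.
\end{proof}

\begin{lem}\label{order}
Let $Y,Y_1$ be admissible surfaces which contain $w$ but not $Z$. If
$i(Y)\leq i(Y_1)$, then $i'(Y)\leq i'(Y_1)$.
\end{lem}

\begin{proof}
Suppose that $m=i'(Y_1)<i'(Y)$. Choose an auxiliary surface $L'$ for $Y'$
not containing $w'$, and put $\wt Y=Y\cup L$. We may assume that
\begin{equation}\label{contain}
 I(Y_1)R_v\subset(I(Z)+I(\wt Y))R_v\quad\text{for every curve }v\in Z\cap\wt Y.
\end{equation}
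Indeed, at $w$ this is the hypothesis. At each of the finitely many other
curves it is achieved by adding to $Y_1$ sufficiently many admissible
surfaces which contain that curve but not $w$. Now choose an auxiliary
surface $L_1$ for $Y_1$ not containing $w$, and put $\wt Y_1=Y_1\cup L_1$.

Let $F$ be a finite set of curves which includes $w$ and $\Sigma_0$, the
curves at which $\wt Y_1$ is singular, the curves $v$ such that $\wt Y'$ is
singular at $v'$, and a curve on each component of $\wt Y$ and of $\wt Y_1$.
Choose $y\in I(\wt Y_1')$ generating this ideal at $w'$; it has order $m$ on
$Z'$. Choose $f\in\fn$ avoiding $F'$. For all large $N$ the surface
 $$H_N=\phi^{-1}V(f^N+y)$$
contains no member of $F$. We consider only such $N$.

The set $H_N\cap\wt Y_1$ does not depend on $N$, and $\wt Y_1$ is regular at
its finitely many curves. So the divisors $H_N|_{\wt Y_1}$ generate a
finitely generated group. Let $G_1,\ldots,G_s$ be members of the family whose
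restrictions generate it. By Proposition~\ref{aux},
 $$H_N=\sum_jn_{Nj}G_j+\dv h_N,\qquad h_N|_{Y_1}=1.$$
Choose $g\in\fm$ which vanishes on the $G_j$ and avoids $F$. Then $h_N$ lies
in $1+I(Y_1)R_g$, and its zero set in $\spec R_g$ is $H_N\setminus V(g)$.
By~\eqref{contain} there is $k_N\in R_g$ with
 $$k_N\equiv h_N\bmod I(Z),\qquad k_N\equiv1\bmod I(\wt Y).$$
The members of $\Sigma_0$ are closed points of $\spec R_g$ outside
$Z\cup\wt Y$, so we can also arrange that $k_N$ avoids them. The closure
$E_N$ of $V(k_N)$ is then an admissible surface. Outside $V(g)$ it is
disjoint from $\wt Y$ and has the same trace on $Z$ as $H_N$.

These properties of $E_N$ are topological, and we now use them in $\spec S$.
The divisors $E_N'|_{\wt Y'}$ are supported on a fixed finite set of curves
at which $\wt Y'$ is regular. As before, there are indices
$N_1,\ldots,N_t$ such that for every $N$
 $$E_N'=\sum_jm_{Nj}E_{N_j}'+\dv u_N,\qquad u_N|_{Y'}=1.$$
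Neither $V(g)$ nor any $E_N$ contains $w$. Choose $b\in\fn\setminus w'$
vanishing on $\phi V(g)$ and on the $E_{N_j}'$. Then $u_N\in1+I(Y')S_b$, and
$u_N$ has the same zero set as $f^N+y$ on $Z'\setminus V(b)$. Since $b$ does
not depend on $N$, this contradicts Lemma~\ref{disc}.
\end{proof}

\begin{prop}\label{mult}
We have $i(D)=i'(D)$ for every admissible divisor $D$ not containing $Z$.
\end{prop}

\begin{proof}
Every $n\geq1$ equals $i(Y)$ for some admissible surface $Y$. To see this,
let $z\in I(Z)$ and $v\in w$ be regular parameters of $R_w$. Alter $z+v^n$
by an element of $w^{n+1}$ so that it avoids $\Sigma_0$, and take the
component of its zero set through $w$. The same holds for $i'$. By
Lemma~\ref{order}, applied to $\phi$ and $\phi^{-1}$, the rule
$i(Y)\mapsto i'(Y)$ is an order preserving bijection of the positive
integers. So it is the identity, and the assertion follows by linearity.
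\end{proof}

\begin{cor}\label{zero}
Let $Y$ be an admissible surface and $D$ an admissible divisor having no
component in common with $Y$. Suppose that $Y$ and $Y'$ are regular at $v$
and $v'$ for every curve $v$ of $Y$ in the support of $D$. If $D|_Y=0$, then
$(\phi_*D)|_{Y'}=0$.\qed
\end{cor}

\section{Units and completions}

Fix distinct curves $w_1,w_2\notin\Sigma_0$. The ideals
 $$\fa_n=w_1^{(n)}+w_2^{(n)},\qquad\fb_n=(w_1')^{(n)}+(w_2')^{(n)}$$
define the adic topologies of $R$ and $S$. The letter $\Sigma$ will denote a
finite set of curves containing $\Sigma_0$, $w_1$ and $w_2$, and $R_\Sigma$
the semilocalization of $R$ at $\Sigma$. Congruences modulo a power of a
curve are understood in the local ring of that curve.

\begin{lem}\label{cong}
Let $\emptyset\ne W\subset\{w_1,w_2\}$, let $Z$ be an admissible surface,
possibly empty, and let $n\geq1$. For all sufficiently large $r$ and $\Sigma$
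the following holds. If $h\in R_\Sigma^\times$ and
 $$h-1\in I(Z)\prod_{w\in W}w^rR_\Sigma,$$
then $\phi_*\dv h=\dv h'$, where $h'|_{Z'}=1$ and
$h'\equiv1\bmod(w')^n$ for $w\in W$.
\end{lem}

\begin{proof}
For $j=1,2,3$ in turn, choose an admissible surface $Y_j$ having at least $n$
components through each $w\in W$ and no component in $Z$, and then an
auxiliary surface $L_j'$ for $(Z\cup Y_j)'$. We arrange that $Y_1\cup L_1$
and $Y_2\cup L_2$ have no common component, and that $Y_3\cup L_3$ contains
no curve of their intersection outside $W$. Put $Z_j=Z\cup Y_j\cup L_j$.
Let $\Sigma$ contain a curve on each component of each $Z_j$, and all $v$
such that some $Z_j$ or $Z_j'$ is singular at $v$ or $v'$. For large $r$,
 $$\sum_jI(Z_j)R_\Sigma=I(Z)\sum_jI(Y_j\cup L_j)R_\Sigma
   \supset I(Z)\prod_{w\in W}w^rR_\Sigma.$$

In a semilocal ring, a unit $1+a+b$ with $a\in I$, $b\in J$ is a product of
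units in $1+I$ and $1+J$. Indeed, $1+a$ is a unit modulo $I\cap J$, and any
unit lifting it will do as the first factor. Hence $h=h_1h_2h_3$ with units
$h_j\in1+I(Z_j)R_\Sigma$. By Corollary~\ref{zero} the divisor
$\phi_*\dv h_j$ restricts to zero on $Z_j'$. So it equals $\dv h_j'$ for a
function $h_j'$ which is $1$ on $(Z\cup Y_j)'$. For $w\in W$ this function
is a unit at $w'$, and $h_j'-1\in I(Y_j')S_{w'}\subset(w')^nS_{w'}$. Take
$h'=h_1'h_2'h_3'$.
\end{proof}

\begin{prop}\label{units}
There is an isomorphism of topological groups
$\Theta:\wh R^\times\to\wh S^\times$ which maps $1+I(Z)\wh R$ onto
$1+I(Z')\wh S$ for every non-empty admissible surface $Z$.
\end{prop}

\begin{proof}
Given $n$, take $r$ and $\Sigma$ as in Lemma~\ref{cong} for $Z=\emptyset$ and
all three sets $W$. For $a\in R^\times$ choose $h\in R_\Sigma^\times$ with
\begin{equation}\label{h}
 h\equiv a\bmod w_1^r,\qquad h\equiv1\bmod w_2^r.
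\end{equation}
Apply the lemma to $h$ at $w_2$ and to $h/a$ at $w_1$. The two functions
obtained have the same divisor, so they differ by a unit $b$ of $S$. Thus
there is $h'$ with
\begin{equation}\label{hh}
 \dv h'=\phi_*\dv h,\qquad h'\equiv b\bmod(w_1')^n,\qquad h'\equiv1\bmod(w_2')^n.
\end{equation}
Put $\Theta_n(a)=b\bmod\fb_n$.

Let $k,k',c$ also satisfy \eqref{h} and~\eqref{hh}. The lemma, applied to
$h/k$ and $W=\{w_1,w_2\}$, gives $u\in S^\times$ congruent to $h'/k'$ modulo
both $(w_1')^n$ and $(w_2')^n$. Hence $b/c\equiv u\equiv1\bmod\fb_n$. So
$\Theta_n$ is well defined and is unchanged when $r$ and $\Sigma$ are
enlarged. It follows that the $\Theta_n$ are compatible homomorphisms. If
$a=1+a_1+a_2$ with $a_j\in w_j^{(r)}$, we may take $h=1+a_2$ and $h'=1$.
Thus $\Theta_n$ kills $1+\fa_r$, and in the limit we get a continuous
homomorphism $\Theta:\wh R^\times\to\wh S^\times$.

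Let $\Theta'$ be the corresponding map for $\phi^{-1}$, and fix $l$. For $n$,
$r$ and $\Sigma$ large enough, \eqref{hh} says that $h'$ may be used to
compute $\Theta_l'(b)$, and \eqref{h} says that the result is $a$ modulo
$\fa_l$. For large $n$ the map $\Theta_l'$ also kills $1+\fb_n$. So
$\Theta'\Theta$ is the identity, and by symmetry $\Theta$ is an isomorphism.

Now let $a\in1+I(Z)$. Enlarge $r$ and $\Sigma$ so that the lemma holds for
$Z$ too. Choose $\epsilon\in R_\Sigma$ congruent to $1$ modulo $w_1^r$ and to
$0$ modulo $v^r$ for the other $v\in\Sigma$. The unit $h=1+(a-1)\epsilon$
satisfies
 $$h-1\in I(Z)w_2^rR_\Sigma,\qquad h/a-1\in I(Z)w_1^rR_\Sigma.$$
So we can take both $h'$ and $h'/b$ to be $1$ on $Z'$, and then
$b\in1+I(Z')$. Therefore $\Theta(a)\in1+I(Z')\wh S$. Continuity and symmetry
finish the proof.
\end{proof}

\begin{prop}\label{three}
If $\dim R=3$, then $\phi$ is realized by an isomorphism $\wh R\to\wh S$.
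\end{prop}

\begin{proof}
The union of the ideals $I(Z)$ in Proposition~\ref{units} is dense in
$\fm\wh R$. So $\Theta$ maps $1+\fm\wh R$ onto $1+\fn\wh S$, and
 $$\ell=\log\circ\,\Theta\circ\exp:\fm\wh R\to\fn\wh S$$
is an additive homeomorphism carrying $I(Z)\wh R$ onto $I(Z')\wh S$.

For $s\in\wh S$ the map $x\mapsto\ell^{-1}(s\ell(x))$ preserves $x\wh R$
whenever $x\in R$ is squarefree and avoids $\Sigma_0$. By
Lemma~\ref{additive} it is multiplication by an element of $\wh R$. The same
is true with the rings interchanged. Hence there is a ring isomorphism
$\theta:\wh R\to\wh S$ with $\ell(ax)=\theta(a)\ell(x)$.

From $\theta(x)\ell(y)=\ell(xy)=\theta(y)\ell(x)$ we get $\ell=c\theta$ for
some $c\in\Frac\wh S$. As $c\,\fn\wh S=\fn\wh S$ and $\wh S$ is normal, $c$ is
a unit. So $\theta(I(Z)\wh R)=I(Z')\wh S$ for admissible $Z$. A curve outside
$\Sigma_0$ is the sum of the ideals of the admissible surfaces through it,
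and Lemma~\ref{curves} applies.
\end{proof}

\section{Subschemes of codimension two}

We now allow any dimension $d\geq3$. The next lemma is a local Lefschetz
theorem of the kind found in~\cite{SGA}.

\begin{lem}\label{formal}
Let $s_1,\ldots,s_{d-2}\in\fn$, and let $\wh C_n$ be the punctured spectrum
of $M_n=\wh S/(s_1^n,\ldots,s_{d-2}^n)$. Then
$\wh S=\varprojlim\Gamma(\wh C_n,\cc O)$.
\end{lem}

\begin{proof}
The kernel and cokernel of $M_n\to\Gamma(\wh C_n,\cc O)$ are the artinian
modules $H^0_\fn(M_n)$ and $H^1_\fn(M_n)$. It suffices to show that their
inverse limits vanish. By local duality, $\varprojlim H^i_\fn(M_n)$ is the
Matlis dual of $H^{-i}_{(s)}(\omega^\bullet)$, where $\omega^\bullet$ is the
normalized dualizing complex of $\wh S$. Since $\wh S$ satisfies Serre's
condition $S_2$, the support of $H^{-j}(\omega^\bullet)$ has dimension at
most $j-2$ for $j<d$ (see~\cite{Sch}). Hence
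$H^r_{(s)}(H^{-j}(\omega^\bullet))=0$ for $r>j-2$. This holds for $j=d$ as
well, because $(s)$ has $d-2$ generators. So
$H^{-i}_{(s)}(\omega^\bullet)=0$ for $i\leq1$.
\end{proof}

\begin{prop}\label{all}
In every dimension $d\geq3$, the homeomorphism $\phi$ is realized by an
isomorphism $\theta:\wh R\to\wh S$.
\end{prop}

\begin{proof}
We use induction, starting from Proposition~\ref{three}. Let $d\geq4$. For
each prime $\fq$ of height $d-1$ there is an isomorphism $\theta_\fq$ between
the completions of $R_\fq$ and $S_{\fq'}$ which realizes the restriction of
$\phi$. By~\eqref{prime}, the divisors $\phi_*\dv x$ are Cartier on the
punctured spectrum of $S$.

Let $s_1,\ldots,s_{d-2}$ be part of a system of parameters of $S$. Put
$C=\phi^{-1}V(s)$, and let $C_n'$ be the punctured spectrum of
$S/(s_1^n,\ldots,s_{d-2}^n)$. Its closed points are the $\fq'$ with
$\fq\in C$ of height $d-1$. Choose two coprime elements of $I(C)$. Let $x,y$
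be powers of them, so high that $\phi_*\dv x$ and $\phi_*\dv y$ contain the
scheme $C_n'$.

For $a\in R^\times$ consider the images under $\phi_*$ of the divisors of
$x$, $y$, $x+y$ and $x+ay$. In the completion of $S_{\fq'}$ they are defined
by the images of these elements under $\theta_\fq$. So their local equations
have a cross-ratio. It defines a section
$\gamma_n(a)\in\Gamma(C_n',\cc O)$ whose expansion at every closed point
$\fq'$ is the image of $\theta_\fq(a)$. This property determines the section,
and $R$ is additively generated by its units. Thus the $\gamma_n$ extend to
compatible ring homomorphisms on $R$. By Lemma~\ref{formal} they give a
homomorphism $\theta:R\to\wh S$. For a prime $\mathfrak Q$ of $\wh S$ over
such a $\fq'$, the elements $\theta(a)$ and $\theta_\fq(a)$ have the same
image in the completion of $\wh S_{\mathfrak Q}$.

Now let $x\in\fm$ be any element vanishing on no component of $C$. Then
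$\gamma_1(x)$ is invertible at the generic points of $C_1'$. So both
$\dv\theta(x)$ and the pull-back of $\phi_*\dv x$ meet $\wh C_1$ only in
primes $\mathfrak Q$ as above, and there they coincide. Every prime divisor
of $\wh S$ meets $\wh C_1$, by Krull's height theorem. Hence the two divisors
are equal, and \eqref{prime} holds for $x$.

In particular $\theta$ is local and extends to $\wh R$. Let
$\theta':\wh S\to\wh R$ be constructed in the same way from $\phi^{-1}$. Then
$\theta'\theta(x)\wh R=x\wh R$ for all $x\in\fm$ avoiding a certain finite
set of primes of height $d-2$. By Lemma~\ref{additive}(2) and symmetry,
$\theta$ and $\theta'$ are mutually inverse. Every prime $\fq$ of height
$d-1$ is generated by such elements $x$. So
$\theta(\fq)\subset\fq'\wh S$, and likewise for $\theta'$. It remains to apply
Lemma~\ref{curves}.
\end{proof}

\begin{thm}[Codimension two]\label{codim}
The formula $\theta(\fa\wh R)=\fa'\wh S$ defines an isomorphism
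$\fa\mapsto\fa'$ between the lattices of ideals of $R$ and $S$ which extends
$\phi$ and preserves products. If $\fa$ has height at least two, then
$\theta$ induces an isomorphism $R/\fa\cong S/\fa'$.
\end{thm}

\begin{proof}
By~\eqref{prime}, $\theta$ and its inverse carry extended ideals to extended
ideals. This proves the first assertion. Let $\fa$ be a proper ideal of
height at least two, and choose coprime $x,y\in\fa$. For $a\in R^\times$ the
cross-ratio
 $$[x',y',(x+y)',(x+ay)']\in S/(x',y')$$
is defined, and its image in $\wh S/(x',y')$ is $\theta(a)$. Hence
\begin{equation}\label{alg}
 \theta(R)\subset S+\fa'\wh S.
\end{equation}
So the isomorphism $\wh R/\fa\wh R\to\wh S/\fa'\wh S$ maps the subring $R/\fa$
into $S/\fa'$. By symmetry it maps it onto $S/\fa'$.
\end{proof}

\section{Reconstructing algebraic and analytic local rings}\label{s:rec}

\begin{prop}\label{hartogs}
Suppose that the good ring $S$ is essentially of finite type over an
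uncountable field $k$, or is a complex analytic local ring. If $g\in\wh S$
lies in $S+\fb\wh S$ for every ideal $\fb$ of $S$ of height at least two,
then $g\in S$.
\end{prop}

\begin{proof}
Since $\wh S\cap\Frac S=S$, it suffices to prove that $g\in\Frac S$. Let
$x_1,\ldots,x_d$ be a system of parameters of $S$. Let $\kappa$ be a
coefficient field of $\wh S$, chosen to contain $k$ in the first case and to
be $\bb C$ in the second. Then $\wh S$ is finite over $P=\kappa[[x]]$. Choose
a $P$-linear injection $\epsilon:\wh S\to P^r$ whose cokernel is killed by
some non-zero $\delta\in P$.

For a non-zero vector $\lambda$ over the ground field, let
$\fb_\lambda\subset S$ be generated by the linear forms in $x$ vanishing at
$\lambda$. It has height $d-1\geq2$. The substitution $x=\lambda t$ turns
$\epsilon$ into a map $\epsilon_\lambda:\wh S\to\kappa[[t]]^r$ which kills
$\fb_\lambda\wh S$.

In the analytic case $S$ is finite over $\bb C\{x\}$, and we take $\epsilon$
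and $\delta$ to be defined over this ring. By hypothesis the components of
$\epsilon(g)$ converge on every line through the origin. A formal series
$\sum g_j$, with $g_j$ homogeneous of degree $j$, having this property is
convergent~\cite{Zo}. Indeed, by Baire's theorem $|g_j|\leq c^{j+1}$ on some
ball, for some $c$ and all $j$, and Bernstein's inequality gives such a bound
on the unit ball. Hence $\delta g\in S$.

In the algebraic case put $E=k(x_2/x_1,\ldots,x_d/x_1)\subset\Frac S$ and
take $\lambda_1=1$. For a finite dimensional $k$-subspace $V$ of $\wh S$ we
have
\begin{equation}\label{rank}
 \dim_k\epsilon_\lambda(V)=\dim_EEV
\end{equation}
for all $\lambda$ outside a hypersurface. To see this, expand the images
under $\epsilon$ of a basis of $V$ into homogeneous components and along a
$k$-basis of $\kappa$. This gives a matrix with finitely many columns, each
row of which consists of forms of one degree in $k[x]$. The left side
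of~\eqref{rank} is its rank at $\lambda$, and the right side is its generic
rank.

Suppose that $g\notin\Frac S$. The ring $S$ is a localization of an algebra
which is an increasing union of finite dimensional subspaces $V_n$, and
$EV_n\cap gEV_n=0$. As $k$ is uncountable, \eqref{rank} yields a $\lambda$
with $\delta(\lambda t)\ne0$ and
 $$\dim\epsilon_\lambda(V_n+gV_n)=2\dim\epsilon_\lambda(V_n)\quad\text{for all }n.$$
The map $\wh S/\fb_\lambda\wh S\to\kappa[[t]]^r$ becomes bijective on
inverting $t=x_1$. So the kernel of $\epsilon_\lambda$ is the saturation of
$\fb_\lambda\wh S$ with respect to $x_1$, which is a proper ideal. Denote
classes modulo it by bars. The displayed equality says that
$\bar g\bar q=\bar p$, with $p,q\in V_n$, forces $\bar q=0$. But by hypothesis
such a relation holds for some $n$ with $q$ a unit of $S$. This is a
contradiction.
\end{proof}

\begin{thm}[Reconstruction]\label{rec}
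Suppose that each of the good rings $R,S$ is either essentially of finite
type over an uncountable field or a complex analytic local ring. Then every
homeomorphism $\spec R\to\spec S$, equivalently every isomorphism
$L_{\serre}(\modd R)\cong L_{\serre}(\modd S)$, is induced by a unique ring
isomorphism $R\to S$.
\end{thm}

\begin{proof}
Let $\theta$ realize the homeomorphism. By~\eqref{alg} and
Proposition~\ref{hartogs} we have $\theta(R)\subset S$, and likewise
$\theta^{-1}(S)\subset R$. So $\theta$ restricts to an isomorphism $R\to S$
taking $\fp$ to $\fp'$. It is unique because its completion is.
\end{proof}

The rings in the first theorem of the introduction are excellent, so that
theorem is proved.

\section{Countable fields and retract rationality}

In this section $k$ is a field of characteristic zero, and homomorphisms are
local homomorphisms of $k$-algebras.

\begin{defs}[Saltman~\cite{Sa}]
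A variety is {\it retract rational\/} if the identity map of some dense open
subset factors through an open subset of an affine space.
\end{defs}

Let $T$ be a retract rational torus of dimension $d\geq1$ and put
$R=\cc O_{T,1}$. Since $T(k)$ is dense in $T$, a translation shows that $R$ is
a retract of the local ring of an affine space at a rational point. So
homomorphisms from $R$ lift along surjections of local $k$-algebras. We need
to preserve surjectivity when lifting.

\begin{lem}\label{lift}
Let $(C,\fm_C)$ be a local algebra essentially of finite type over $k$, with
residue field $k$ and $\dim C<d$. Let $J\subset\fm_C^2$ be an ideal. Then every
surjection $R\to C/J$ lifts to a surjection $R\to C$.
\end{lem}

\begin{proof}
Take any lift $\alpha:R\to C$, and let $a\in T(C)$ be the corresponding point.
Under every lift the maximal ideal of $R$ generates $\fm_C$. By Nakayama's
lemma it is enough to find a lift which is finite.

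By Zariski's main theorem, $C$ is the localization of a finite
$\alpha(R)$-subalgebra $C_0$ at a maximal ideal $\fm_0$. The ring
$C_0/(J\cap C_0)=C/J$ is local. So there is $h\in J\cap C_0$ which lies in no
maximal ideal of $C_0$ other than $\fm_0$.

The torus $T$ is a quotient $\rho:P\to T$ of the torus of units of a finite
\'etale $k$-algebra $E$. Replacing $E$ by $E\times E$ and $\rho$ by
$(p_1,p_2)\mapsto\rho(p_1/p_2)$, we may assume that $\rho$ kills scalars. For
$e\in E$ the point
 $$a_e=a\,\rho(1+he)\in T(C)$$
defines another lift $\alpha_e$. We show that it is finite for general $e$.
Let $\fp$ be a minimal prime of $C$ and $F=\Frac(C/\fp)$. As $R$ is excellent,
it suffices to prove that $C/\fp$ is integral over the image of $\alpha_e$.
So we must show that every valuation ring $V$ of $F$ dominating this image
contains $C/\fp$.

We claim that $h\in\fm_V$ for all such $V$ if $e$ is general. This is clear
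if $h\in\fp$. Otherwise regard $E$ as an affine space, and let
$Z\subset T\times\bb A^1\times E$ be the closure of the image of
$\spec F\times P$ under $p\mapsto(a\rho(p),1/h,p)$. Then
$\dim Z\leq d-1+\dim E$. The group $P$ acts on $Z$ through the first and third
factors, and acts transitively on $T$. So the fibre of $Z$ over $1\in T$ has
dimension less than $\dim E$. Choose $e$ outside the closure of the image of
this fibre under $(1,\mu,p)\mapsto p-\mu$. The $F$-point $(a_e,1/h,1/h+e)$
lies on $Z$. If $1/h$ belonged to $V$, it would specialize to a point
$(1,\mu,\mu+e)$ of $Z$. This proves the claim.

It follows that $\rho(1+he)$ specializes to $1$, so $V$ dominates the image
of $\alpha$ as well. Hence $V$ contains the image of $C_0$. Its centre on
$C_0$ is a maximal ideal containing $h$, which must be $\fm_0$. Therefore
$V\supset C/\fp$.
\end{proof}

\begin{thm}[Countable fields]\label{count}
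Let $k$ be countable, and let $T,T'$ be retract rational tori of the same
dimension. Then $R=\cc O_{T,1}$ and $S=\cc O_{T',1}$ have homeomorphic spectra.
Moreover, the homeomorphism extends to an isomorphism $\fa\mapsto\fa'$ of the
lattices of ideals such that $R/\fa\cong S/\fa'$ for every $\fa\ne0$.
\end{thm}

\begin{proof}
We may assume that the dimension is positive. We construct descending chains
of non-zero ideals $I_n,J_n$ and compatible isomorphisms $R/I_n\cong S/J_n$.
Start with the squares of the maximal ideals. Suppose that stage $n$ has been
reached, and let $0\ne s\in S$. Put $J_{n+1}=sJ_n$. By Lemma~\ref{lift} the
surjection $R\to S/J_n$ lifts to a surjection $R\to S/J_{n+1}$. Its kernel
$I_{n+1}$ lies in $I_n$, and is non-zero for dimension reasons. A symmetric
step puts $I_{n+1}$ inside any given non-zero principal ideal of $R$.

Both rings are countable. Alternating the two steps, we can ensure that every
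non-zero ideal of $R$ contains some $I_n$, and every non-zero ideal of $S$
some $J_n$. The isomorphisms then match the non-zero ideals and their quotient
rings. Matching $0$ with $0$, we get an order isomorphism of the sets of
primes, that is, a homeomorphism.
\end{proof}

The norm one torus $T$ of $\bb Q(\sqrt[5]{2})/\bb Q$ has dimension four. It is
retract rational but not stably rational~\cite[Theorem~3.1]{En}. Taking
$T'=\bb G_m^4$ gives the example announced in the introduction. The fields of
fractions of the two local rings are not isomorphic, so uncountability cannot
be omitted from Theorem~\ref{rec}.

We finish by showing that retract rationality is the right hypothesis in
Theorem~\ref{count}: for tori over $\bb Q$ it can itself be read off from a
lattice of Serre subcategories.

\begin{cor}
A torus $T$ of dimension $d$ over $\bb Q$ is retract rational if and only if
the rings $R=\cc O_{T\times\bb G_m^3,1}$ and
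$S=\bb Q[x_1,\ldots,x_{d+3}]_{(x_1,\ldots,x_{d+3})}$ have homeomorphic spectra.
\end{cor}

\begin{proof}
Necessity follows from Theorem~\ref{count}. For the converse, write
$\cc O_{T,1}=R/\fa$ with $\fa$ of height three. This ring is standard \'etale
over a local ring of $\bb A^d$, so it is a quotient of a local ring $D$ of
$\bb A^{d+1}$. By Theorem~\ref{codim} we have $S/\fa'\cong\cc O_{T,1}$. Lift
the resulting surjection to a homomorphism $S\to D$. Its kernel $\fb'$ lies
in $\fa'$, and has height at least two by comparison of transcendence
degrees. Applying Theorem~\ref{codim} again, we obtain maps
 $$\cc O_{T,1}\to R\to R/\fb\cong S/\fb'\to D\to\cc O_{T,1}$$
whose composite is the identity. Spreading them out over open subsets shows
that $T$ is retract rational.
\end{proof}

\end{document}
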